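\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hy}{\mathbb H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\mi}{\mathrm i}
\newcommand{\ty}[1]{\mathrm{#1}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ut}{U}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\scal}{scal}
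\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\ad}{ad}

\title[Spectral uniqueness of symmetric spaces]{Irreducible compact symmetric spaces are determined by their spectra on functions and one-forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every irreducible symmetric space of compact type is determined, among all closed Riemannian manifolds, by the spectra of the Laplacian on functions and on $1$-forms.
This covers every rank, the compact simple Lie groups and the spaces that are not simply connected.
Nothing is assumed about the topology or the symmetries of the competing manifold.

Heat invariants show that a competitor is locally symmetric.
The main tools for identifying it are a formula for its rank in terms of Gauss sums of its eigenvalues, and the long-time behavior of the heat kernel of its noncompact dual.
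\end{abstract}

\maketitle

\section{Introduction}

For a closed Riemannian manifold $M$, let $\Delta_p$ be the Hodge Laplacian on $p$-forms, and let $\Spec_p(M)$ be its spectrum, counted with multiplicities.
Even taken together, these spectra do not determine $M$ in general (see \cite{Sunada}).
Symmetric spaces have long been expected to be exceptions.
When arbitrary competitors are allowed, the classical evidence comes from spheres.

\begin{theorem}[Tanno \cite{Tanno}, 1973]
For $n\leq6$, the round sphere $S^n$ is determined by $\Spec_0$ among closed orientable Riemannian manifolds.
\end{theorem}

\begin{theorem}[Patodi \cite{Patodi}, 1970]
For every $n$, the round sphere $S^n$ is determined by $\Spec_0$ and $\Spec_1$.
\end{theorem}

For other symmetric spaces there is a local result.

\begin{theorem}[Donnelly \cite{Donnelly}, 1974]
The spectra $\Spec_0$, $\Spec_1$ and $\Spec_2$ decide whether a closed Riemannian manifold is Einstein and locally symmetric.
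\end{theorem}

Donnelly's theorem does not say which symmetric space covers the manifold, nor which quotient of it one has.
Later uniqueness theorems have mostly restricted the competitors.
Liu and Xu \cite{LiuXu} recently proved that any single $\Spec_p$ determines $\C P^n$ among K\"ahler manifolds.
Gordon and Sutton \cite{GordonSutton} showed that only finitely many compact symmetric spaces can share the same $\Spec_0$.
Lauret and Rodr\'iguez \cite{LR1} asked whether $\Spec_0$ singles out a symmetric metric among the homogeneous metrics on the same manifold.
This holds in rank one \cite{BLP}, and within the known families of homogeneous metrics on irreducible spaces of non-group type \cite{LR1,LR2}.
Among left-invariant metrics, bi-invariant metrics are spectrally isolated \cite{GSS}, and those of $\Sp(n)$ are spectrally unique \cite{Lauret}.

Behind these works lies a question with no restriction on the competitors.

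\begin{question}\label{question}
Is every irreducible symmetric space of compact type determined by its Laplace spectra among all closed Riemannian manifolds?
\end{question}

We show that the answer is yes, and that two spectra suffice.

\begin{theorem}\label{thm:main}
Let $X$ be an irreducible symmetric space of compact type, not necessarily simply connected, and let $M$ be any closed Riemannian manifold.
If
\[
\Spec_0(M)=\Spec_0(X)\qquad\text{and}\qquad \Spec_1(M)=\Spec_1(X),
\]
then $M$ is isometric to $X$.
\end{theorem}

In particular, the question of Lauret and Rodr\'iguez has an affirmative answer for every irreducible space, including every compact simple Lie group, once $1$-forms are admitted.
No classification of homogeneous metrics is needed.
We stress that the proof uses $\Spec_1$ in an essential way.
It does not decide whether $\Spec_0$ alone suffices, either for round spheres of dimension at least $7$ or for a general simple group among its left-invariant metrics.

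The first step of the proof is a variant of Donnelly's argument that avoids $2$-forms.
It shows that $M$ is a finite quotient of a product of compact symmetric spaces.
The new work is to identify this product.
The heat invariants used in the first step cannot do it: for example, the curvature operators of $\Sp(8)/\Ut(8)$ and of $(\ty E_7/\SU(8))\times S^2$, with their standard metrics, have the same eigenvalues and multiplicities.

We therefore extract two further invariants from $\Spec_0$.
The rank is read from the distribution of the eigenvalues modulo large primes.
The number of restricted roots is read from the full sequence of heat invariants, which turns out to determine the long-time decay of the heat kernel of the noncompact dual.
These invariants are additive under products, and they force irreducibility apart from a short list of coincidences.
We exclude the latter using low eigenvalues.

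\begin{remark}
Irreducibility cannot be dropped.
Consider the subgroups
\[
C_1=\langle110000,001100,000011\rangle,\qquad C_2=\langle110000,101000,111111\rangle
\]
of $\Z_2^6$, acting on $(S^3)^6$ by antipodal maps.
They have the same number of elements of each weight, so they are almost conjugate in $\Z_2^6\rtimes S_6$.
By Sunada's method \cite{Sunada,DeTurckGordon}, the symmetric spaces $(S^3)^6/C_i$ are isospectral on $p$-forms for all $p$.
They are not isometric, because no permutation of the factors takes $C_1$ to $C_2$.
\end{remark}

Section~\ref{sec:prelim} collects the facts on symmetric spaces that we need.
Section~\ref{sec:local} proves local symmetry, and Section~\ref{sec:invariants} constructs the new spectral invariants.
The universal cover of $M$ is identified in Section~\ref{sec:cover}, and the proof is completed in Section~\ref{sec:unique}.

\section{Spectra of symmetric spaces}\label{sec:prelim}

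In this section we fix notation and record standard data.
We use Cartan's labels, with
\[
\ty{AII}(m)=\SU(2m)/\Sp(m),\quad \ty{CI}(m)=\Sp(m)/\Ut(m),\quad \ty{DIII}(m)=\SO(2m)/\Ut(m).
\]
The oriented real, the complex and the quaternionic Grassmannians of $r$-planes in dimension $\ell=r+q$ are $\ty{BDI}(r,q)$, $\ty{AIII}(r,q)$ and $\ty{CII}(r,q)$.
Restricted roots and their multiplicities are listed in \cite[Ch.~X]{Helgason1}.

\subsection{Spherical representations}\label{subsec:spherical}
Let $Y=G/K$ be a simply connected symmetric space of compact type, possibly reducible.
Here $G$ is the identity component of $\Iso(Y)$, and $\fg=\fk\oplus\fp$ is the Cartan decomposition.
We always use the \emph{standard metric}, given by minus the Killing form of $\fg$.
It is the only invariant metric with $\Rc=\frac12g$.

Let $\Sigma$ be the restricted root system, and $\rho$ half the sum of the positive restricted roots with multiplicities.
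We set
\[
n=\dim Y,\qquad r=\operatorname{rank}Y,\qquad w=n-8|\rho|^2,
\]
and we let $N$ be the number of indivisible positive roots in $\Sigma$.
These four numbers are additive under products.

By the Cartan--Helgason theorem \cite[Ch.~V, \S4]{Helgason2},
\[
L^2(Y)=\bigoplus_{\lambda\in\Lambda^+}V_\lambda,
\]
where the $V_\lambda$ are pairwise inequivalent irreducible $G$-modules and $\Lambda^+$ is the dominant cone of a lattice $\Lambda$ of rank $r$.
The Laplacian acts on $V_\lambda$ by
\[
c(\lambda)=\langle\lambda,\lambda+2\rho\rangle,
\]
a quadratic polynomial on $\Lambda$ with rational coefficients.
By Weyl's formula, $d_\lambda=\dim V_\lambda$ is a polynomial in $\lambda$ of degree $n-r$, whose leading form is positive on the open chamber.

Let $Z$ be the centralizer of $G$ in $\Iso(Y)$.
It is a finite abelian group, and the symmetric spaces covered by $Y$ are the quotients $\Gamma\backslash Y$ with $\Gamma\subset Z$.
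It acts on $V_\lambda$ by a character $\chi_\lambda$, and $\chi_{\lambda+\lambda'}=\chi_\lambda\chi_{\lambda'}$.
If $\lambda$ is an integer combination of elements of $2\Sigma$, then $\chi_\lambda$ is trivial, so $V_\lambda$ descends to all these quotients.
For $Y$ irreducible, $Z$ is cyclic unless $\Sigma$ is of type $\ty D_r$ with $r$ even, in which case $Z\simeq\Z_2\times\Z_2$ (see \cite[Ch.~VI]{Loos}).

\subsection{The curvature operator}
Write $\fk=\bigoplus_j\fk_j$ as a sum of simple and one-dimensional ideals, each contained in a single irreducible factor.
Define $\mu_j\in(0,1]$ by
\[
-\tr\big((\ad U)^2|_\fp\big)=\mu_j|U|^2\qquad\text{for }U\in\fk_j.
\]
Thus $1-\mu_j$ is the ratio between the Killing forms of $\fk_j$ and $\fg$, tabulated in \cite[p.~37]{DAtriZiller}.
The curvature operator is $b^*b$, where $b\colon\Lambda^2\fp\to\fk$ is the bracket.
Since $bb^*=\mu_j/2$ on $\fk_j$, the additive invariants $m_k=\sum_j\mu_j^k\dim\fk_j$ satisfy
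\begin{equation}\label{eq:moments}
m_1=\scal=\tfrac n2,\qquad m_2=|R|^2,\qquad m_3=\widehat R:=R_{ijkl}R_{klpq}R_{pqij}.
\end{equation}
Our sign convention is that $R_{ijij}$ is a sectional curvature.

We call $Y$ \emph{uniform} if all the $\mu_j$ have a common value $\mu$.
By the Cauchy--Schwarz inequality, this happens if and only if $m_1m_3=m_2^2$, and then $\mu=m_2/m_1$.

The irreducible uniform spaces are listed in Table~\ref{table:uniform}, where $h$ is the Coxeter number.
The other irreducible spaces are not uniform, for the following reasons.
\begin{itemize}
\item A Hermitian space other than $S^2$ has $\mu_j=1$ on the center of $\fk$, and $\mu_j<1$ elsewhere.
\item The values for $\ty{BDI}(r,q)$ are $\frac{q}{\ell-2}$ and $\frac{r}{\ell-2}$. Those for $\ty{CII}(r,q)$ are $\frac q{\ell+1}$ and $\frac r{\ell+1}$.
\item The values for $\ty G$, $\ty{FI}$, $\ty{EII}$, $\ty{EVI}$, $\ty{EIX}$ are $(\frac12,\frac56)$, $(\frac59,\frac79)$, $(\frac12,\frac56)$, $(\frac49,\frac89)$, $(\frac25,\frac{14}{15})$ respectively.
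\end{itemize}

\begin{table}[ht]
\renewcommand{\arraystretch}{1.3}
$\begin{array}{lccc}
Y&n&r&\mu\\ \hline
\text{compact simple Lie group}&&&\frac12\\
\ty{AI},\ \ty{BDI}(r,r),\ \ty{EI},\ \ty{EV},\ \ty{EVIII}&&&\frac12+\frac1h\\
S^m,\ m\geq4&m&1&\frac1{m-1}\\
\ty{AII}(m),\ m\geq3&(m-1)(2m+1)&m-1&\frac{m-1}{2m}\\
\ty{CII}(m,m),\ m\geq2&4m^2&m&\frac m{2m+1}\\
\ty{EIV}&26&2&\frac14\\
\ty{FII}&16&1&\frac29
\end{array}$
\medskip
\caption{Irreducible uniform spaces. The second row consists of the split spaces of types $\ty A$, $\ty D$, $\ty E$, including $S^2$.}\label{table:uniform}
\end{table}

\subsection{Numerical data}
For an irreducible non-uniform space, $\Sigma$ is of type $\ty G_2$, $\ty F_4$, $\ty B_r$, $\ty C_r$ or $\ty{BC}_r$.
In the last three cases $N=r^2$.
Let $a,b,c$ then be the multiplicities of $e_i\pm e_j$, $e_i$, $2e_i$, and put $x=n/r=1+a(r-1)+b+c$.
We have
\[
\rho=\sum_i\big(a(r-i)+\tfrac b2+c\big)e_i,\qquad |e_i|^{-2}=2\big(2a(r-1)+b+4c\big).
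\]
Hence
\begin{equation}\label{eq:rho}
8|\rho|^2=r\,\frac{(x-1+c)^2+\frac13a^2(r^2-1)}{x-1+3c+a(r-1)},
\end{equation}
which gives Table~\ref{table:BC}.

\begin{table}[ht]
\renewcommand{\arraystretch}{1.5}
$\begin{array}{llccc}
Y&&(a,c)&n&w\\ \hline
\ty{BDI}(r,q)&q>r\geq2&(1,0)&rq&r^2-\frac{2r(r-1)(2r-1)}{3(\ell-2)}\\
\ty{AIII}(r,q)&q\geq r,\ q\geq2&(2,1)&2rq&2r^2-\frac{2r(4r^2-1)}{3\ell}\\
\ty{CII}(r,q)&q>r&(4,3)&4rq&4r^2-\frac{r(16r^2+12r-1)}{3(\ell+1)}\\
\ty{CI}(r)&r\geq2&(1,1)&r(r+1)&\frac{r(r+2)}3\\
\ty{DIII}(2r)&r\geq2&(4,1)&2r(2r-1)&\frac{4r(r-1)}3+\frac r{2r-1}\\
\ty{DIII}(2r+1)&r\geq2&(4,1)&2r(2r+1)&\frac{8r^2+1}6\\
\ty{EIII}&r=2&(6,1)&32&\frac{23}3\\
\ty{EVII}&r=3&(8,1)&54&\frac{115}9
\end{array}$
\medskip
\caption{Irreducible non-uniform spaces with $N=r^2$.}\label{table:BC}
\end{table}

Formula \eqref{eq:rho} also applies in rank one.
For $S^m$, $\C P^m$, $\Hy P^m$ and $\ty{FII}$, the values of $w$ are
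\begin{equation}\label{eq:w-rank1}
1,\qquad\frac{2m}{m+1},\qquad\frac{4m-1}{m+2},\qquad\frac{23}9,
\end{equation}
all in $[1,4)$.
The eigenvalues of these spaces are, for integers $k\geq0$,
\begin{equation}\label{eq:spec-rank1}
\frac{k(k+m-1)}{2(m-1)},\qquad\frac{k(k+m)}{m+1},\qquad\frac{k(k+2m+1)}{2(m+2)},\qquad\frac{k(k+11)}{18}.
\end{equation}

Table~\ref{table:exc} lists all the irreducible spaces with $\Sigma$ of type $\ty F_4$, $\ty E_7$ or $\ty E_8$, together with their first positive eigenvalue $\lambda_1$ (see \cite[Appendix]{Urakawa}).
The second positive eigenvalues of $\ty{FI}$ and $\ty{EV}$ are $\frac{20}9$ and $\frac{19}9$.

\begin{table}[ht]
\renewcommand{\arraystretch}{1.4}
$\begin{array}{c|ccccc|cc|cc}
Y&\ty{FI}&\ty{EII}&\ty F_4&\ty{EVI}&\ty{EIX}&\ty{EV}&\ty E_7&\ty{EVIII}&\ty E_8\\ \hline
n&28&40&52&64&112&70&133&128&248\\
w&\frac{32}3&14&\frac{52}3&20&\frac{156}5&\frac{77}3&\frac{133}3&\frac{136}3&\frac{248}3\\
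\lambda_1&\frac{13}9&\frac32&\frac43&\frac{14}9&\frac85&\frac53&\frac{19}{12}&\frac{31}{15}&2
\end{array}$
\medskip
\caption{Spaces with $\Sigma$ of type $\ty F_4$, $\ty E_7$, $\ty E_8$. The labels $\ty F_4$, $\ty E_7$, $\ty E_8$ denote the group manifolds.}\label{table:exc}
\end{table}

\section{Local symmetry}\label{sec:local}

From now on $X$ and $M$ are as in Theorem~\ref{thm:main}.
We rescale both so that $X=\Gamma_0\backslash Y$, with $Y$ irreducible and standard and $\Gamma_0\subset Z$.
The spectrum $\Spec_0$ shows that $M$ is connected and has the same dimension and volume as $X$.
The following proposition is essentially due to Patodi and Donnelly.
We include the proof because only two spectra are available to us.

\begin{proposition}\label{prop:local}
We have $M=\Gamma\backslash Y'$, where $Y'$ is a simply connected symmetric space of compact type with its standard metric, and $\Gamma$ is a finite group of isometries acting freely.
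The spaces $Y$ and $Y'$ have the same $m_1,m_2,m_3$, and $\dim\Iso(M)=\dim\Iso(X)$.
\end{proposition}

\begin{proof}
Write $\tr e^{-t\Delta_p}\sim(4\pi t)^{-n/2}\sum_ja_j^pt^j$.
By \cite{Patodi,Gilkey}, we have $6a_1^0=\int\scal$ and
\begin{align*}
360\,a_2^0&=\int\big(5\scal^2-2|\Rc|^2+2|R|^2\big),\\
360\,(a_2^1-na_2^0)&=\int\big(-60\scal^2+180|\Rc|^2-30|R|^2\big).
\end{align*}
Eliminating $|R|^2$, we see that $\int(\scal^2+10|\Rc|^2)$ is the same for $M$ and $X$.
This integral is at least $(1+\frac{10}n)(\int\scal)^2/\vol$.
Equality holds exactly when $\Rc$ is a constant multiple of the metric, which is the case for $X$.
Hence $M$ satisfies $\Rc=\frac12g$, and then $\int|R|^2$ is also the same for $M$ and $X$.

For manifolds with $\Rc=\frac12g$, let $\equiv$ denote equality up to a linear combination of $\vol$ and $\int|R|^2$ with coefficients depending only on $n$.
Put $\mathring R=R_{ikjl}R_{kplq}R_{piqj}$.
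Gilkey's formula for the coefficient $a_3$ of a Laplace type operator (\cite{Gilkey}; see also \cite[(4.29)]{Vassilevich}) gives
\begin{align*}
7!\,a_3^0&\equiv\int\big(-3|\nabla R|^2+\tfrac{44}9\widehat R+\tfrac{80}9\mathring R\big),\\
360\,(a_3^1-na_3^0)&\equiv\int\big(4|\nabla R|^2-6\widehat R-12\mathring R\big).
\end{align*}
Let us explain the second line.
The Weitzenb\"ock term of $\Delta_1$ is constant, and the curvature $\Omega$ of $T^*M$ is divergence free.
So the only terms of the formula that matter are
\[
\tr\big(8\,\Omega_{ij;k}\Omega_{ij;k}+12\,\Omega_{ij;kk}\Omega_{ij}+6R_{ijkl}\Omega_{ij}\Omega_{kl}-12\,\Omega_{ij}\Omega_{jk}\Omega_{ki}\big),
\]
written in our sign convention, with $(\Omega_{ij})_{ab}=R_{ijab}$.

Lichnerowicz's identity \cite{Lichnerowicz} for these Einstein manifolds reads
\[
\int|\nabla R|^2=\int\big(\widehat R+4\mathring R-|R|^2\big).
\]
Using it to eliminate $\mathring R$, we get
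\[
7!\,a_3^0\equiv\int\big(-\tfrac79|\nabla R|^2+\tfrac83\widehat R\big),\qquad
360\,(a_3^1-na_3^0)\equiv\int\big(|\nabla R|^2-3\widehat R\big).
\]
This system has determinant $-\frac13$.
Therefore $\int|\nabla R|^2$ and $\int\widehat R$ are the same for $M$ and $X$.
In particular $\nabla R=0$ on $M$.
Myers' theorem gives $M=\Gamma\backslash Y'$ as stated, and \eqref{eq:moments} gives the equality of the $m_k$.

Finally, on a closed manifold with $\Rc=\frac12g$, a coclosed $1$-form $\alpha$ satisfies $\Delta_1\alpha=\alpha$ if and only if it is dual to a Killing field \cite{Lichnerowicz}.
By the Hodge decomposition, the dimension of the isometry group is the multiplicity of $1$ in $\Spec_1$ minus its multiplicity in $\Spec_0$.
\end{proof}

\section{Hearing the root system}\label{sec:invariants}

The goal of this section is to show that $Y$ and $Y'$ have the same $r$, $N$ and $w$, and to obtain one more invariant for Lie groups.

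\subsection{The rank}
For a closed manifold $M$ and $\theta\in\R$, we set
\[
\mathcal G_p(\theta)=\lim_{t\to0^+}\frac{\tr e^{(\mi\theta-t)\Delta_p}}{\tr e^{-t\Delta_0}}
\]
whenever the limit exists.
It depends only on $\Spec_0(M)$ and $\Spec_p(M)$.

We will use the following fact about Riemann sums.
Let $L\subset\Lambda$ have finite index, and let $\varphi\colon L\to\C$ be periodic modulo a subgroup of finite index, with mean $\langle\varphi\rangle$.
Splitting $L$ into cosets of that subgroup, we find
\begin{equation}\label{eq:riemann}
\lim_{t\to0^+}t^{n/2}\sum_{\lambda\in L\cap\Lambda^+}\varphi(\lambda)\,d_\lambda\,e^{-tc(\lambda)}=C_L\,\langle\varphi\rangle ,
\end{equation}
with $C_L>0$ independent of $\varphi$.
The limit is unchanged if we alter the lower order terms of $d_\lambda$ and $c(\lambda)$, or omit the $\lambda$ within a bounded distance of the walls.

\begin{lemma}\label{lem:rank}
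Let $Y$ be any standard simply connected symmetric space of compact type, of rank $r$, and let $\Gamma$ be a finite group of isometries acting freely.
Let $D$ be a positive integer such that $Dc$ has integer coefficients in a basis of $\Lambda$.
Then $\Gamma\backslash Y$ satisfies
\[
|\mathcal G_0(2\pi D/\varpi)|=\varpi^{-r/2}\qquad\text{for every large prime }\varpi.
\]
\end{lemma}

\begin{proof}
Each $\gamma\in\Gamma$ normalizes $G$, so it permutes the $V_\lambda$.
Let $\psi_\lambda(\gamma)$ be its trace on $V_\lambda$ if $\gamma V_\lambda=V_\lambda$, and $0$ otherwise.
On $\Gamma\backslash Y$ we have
\begin{equation}\label{eq:average}
\tr e^{(\mi\theta-t)\Delta_0}=\frac1{|\Gamma|}\sum_{\gamma\in\Gamma}\sum_{\lambda\in\Lambda^+}\psi_\lambda(\gamma)\,e^{(\mi\theta-t)c(\lambda)}.
\end{equation}

We claim that each $\gamma\notin Z$ contributes $o(t^{-n/2})$.
By Schur's lemma, the operator $\int_Gg\gamma^{-1}g^{-1}\,dg$ acts on $V_\lambda$ by the scalar $\overline{\psi_\lambda(\gamma)}/d_\lambda$.
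If $p_t$ is the heat kernel of $Y$, this gives
\[
\sum_\lambda\frac{|\psi_\lambda(\gamma)|^2}{d_\lambda}e^{-tc(\lambda)}
=\int_G\int_Yp_t\big(y,\gamma g\gamma^{-1}g^{-1}y\big)\,dy\,dg.
\]
The centralizer of $\gamma$ in $G$ is a proper closed subgroup, and the fixed set of a nontrivial isometry has measure zero.
So the two arguments of $p_t$ differ for almost every $(g,y)$.
Now $t^{n/2}p_t$ is bounded for $t\leq1$ and tends to $0$ off the diagonal.
The right-hand side is therefore $o(t^{-n/2})$.
Since $\sum_\lambda d_\lambda e^{-tc(\lambda)}=O(t^{-n/2})$, the Cauchy--Schwarz inequality proves the claim.

For $\gamma\in\Gamma\cap Z$ we have $\psi_\lambda(\gamma)=d_\lambda\chi_\lambda(\gamma)$.
Extend $\lambda\mapsto\chi_\lambda$ to a homomorphism on $\Lambda$, and let $L$ be the finite index subgroup of those $\lambda$ with $\chi_\lambda$ trivial on $\Gamma\cap Z$.
Then \eqref{eq:average} equals
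\[
\frac{|\Gamma\cap Z|}{|\Gamma|}\sum_{\lambda\in L\cap\Lambda^+}d_\lambda\,e^{(\mi\theta-t)c(\lambda)}+o(t^{-n/2}).
\]
By \eqref{eq:riemann},
\[
\mathcal G_0(2\pi D/\varpi)=\varpi^{-r}\sum_{\lambda\in L/\varpi L}e^{2\pi\mi Dc(\lambda)/\varpi}.
\]
The quadratic part of $Dc$ is nondegenerate modulo every large prime.
So the last sum is a Gauss sum in $r$ variables, of absolute value $\varpi^{r/2}$.
\end{proof}

\subsection{The number of roots}
We next pass to the noncompact dual, for which the heat invariants determine the heat kernel on the diagonal at all times.

\begin{lemma}\label{lem:dual}
Let $Y$ and $Y'$ be standard simply connected symmetric spaces of compact type and of the same dimension.
If all the pointwise heat coefficients of $\Delta_0$ agree, then $Y$ and $Y'$ have the same $|\rho|^2$ and the same $r+2N$.
\end{lemma}

\begin{proof}
Let $P(t)$ be the value on the diagonal of the heat kernel of the noncompact dual of $Y$, and define $P'(t)$ similarly.
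The $j$-th heat coefficient of a symmetric space is a universal homogeneous polynomial of degree $j$ in $R$, and duality changes $R$ into $-R$.
Thus $P$ and $P'$ have the same asymptotic expansion as $t\to0$.
We claim that $P=P'$.

By Flensted-Jensen's reduction to the complex case \cite[\S6]{FlenstedJensen}, $P(t)$ is a constant multiple of the integral over $K_\C/K$ of the heat kernel of $G_\C/G$, taken at a time proportional to $t$.
The latter kernel is explicit \cite{Gangolli}.
In exponential coordinates $U\in\fg$, it is a Gaussian multiplied by $e^{-\beta t}$, with $\beta>0$, and by $(\det S(U))^{-1/2}$.
Here
\[
S(U)=\frac{\sinh(\kappa\,\mi\ad U)}{\kappa\,\mi\ad U}
\]
for a constant $\kappa>0$.
The Jacobian of the exponential map of $K_\C/K$ is $\det(S(U)|_\fk)$.
After rescaling $U$, we obtain
\[
t^{n/2}P(t)=e^{-\beta t}\int_\fk e^{-|U|^2}J(\sqrt t\,U)\,dU,
\]
where $J$ is a dilate of a constant multiple of $\big(\det(S|_\fk)/\det(S|_\fp)\big)^{1/2}$.
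The eigenvalues of $S(U)$ are real and at least $1$.
So $J$ is real analytic on all of $\fk$, even, and of at most exponential growth.

The factor $e^{-\beta t}=\pi^{-1/2}\int_\R e^{-y^2}\cos(2\sqrt{\beta t}\,y)\,dy$ can be absorbed by adding one variable.
Adding further variables on which $J$ does not depend, we may use the same number $d$ of variables for $Y$ and for $Y'$.
In polar coordinates,
\[
t^{n/2}P(t)=\int_0^\infty e^{-u^2}u^{d-1}\,\bar J(\sqrt t\,u)\,du,
\]
with $\bar J$ even, real analytic on $\R$ and of at most exponential growth.
The same holds for $P'$ with a function $\bar J'$.
The coefficient of $t^j$ in the expansion at $t=0$ is $\bar J^{(2j)}(0)$ times a positive number depending only on $j$ and $d$.
Hence $\bar J$ and $\bar J'$ have the same Taylor series at $0$, so they are equal.
This proves the claim.

On the other hand, the spherical Plancherel formula \cite[Ch.~IV]{Helgason2} gives
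\[
P(t)=C\int_{\R^r}e^{-t(|\xi|^2+|\rho|^2)}\,|\mathbf c(\xi)|^{-2}\,d\xi,
\]
where $\mathbf c$ is Harish-Chandra's function.
By the Gindikin--Karpelevich formula, $|\mathbf c(\xi)|^{-2}$ has polynomial growth.
Near $0$ it is a positive continuous function times $\prod_\alpha\langle\alpha,\xi\rangle^2$, the product being over the $N$ indivisible positive roots.
Thus $P(t)\sim C'\,t^{-(r+2N)/2}e^{-|\rho|^2t}$ as $t\to\infty$, with $C'>0$, and the lemma follows.
\end{proof}

\subsection{Root lengths of Lie groups}
In the next statement, roots are measured with the Killing form of the group itself.
A long root of a simple factor then has squared length $1/h^\vee$, where $h^\vee$ is the dual Coxeter number.

\begin{lemma}\label{lem:lengths}
Let $H$ and $H'$ be compact connected semisimple Lie groups, with their standard metrics as symmetric spaces.
If they have the same $\Spec_0$ and $\Spec_1$, then their roots have the same lengths, counted with multiplicities.
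\end{lemma}

\begin{proof}
Let $L$ be the weight lattice of $H$, let $W_\lambda$ be the irreducible representation with highest weight $\lambda$, and let $\delta$ be half the sum of the positive roots.
Write $c_H(\lambda)=|\lambda+\delta|^2-|\delta|^2$.
The $1$-forms decompose as $\bigoplus_\lambda W_\lambda^*\otimes(W_\lambda\otimes\mathfrak h)$, and $\Delta_1$ acts as the Casimir operator of $H\times H$ \cite{IkedaTaniguchi}.

If $\lambda$ is far enough from the walls, then $W_\lambda\otimes\mathfrak h=\bigoplus_\beta W_{\lambda+\beta}$, where $\beta$ runs over the weights of the adjoint representation with multiplicities.
The eigenvalue on $W_\lambda^*\otimes W_{\lambda+\beta}$ is
\[
c_H(\lambda)+c_H(\lambda+\beta)=2\big|\lambda+\delta+\tfrac\beta2\big|^2-2|\delta|^2+\tfrac12|\beta|^2.
\]
The remaining $\lambda$ contribute $o(t^{-n/2})$ to the trace defining $\mathcal G_1$.

Choose $D$ so that $D\langle\cdot,\cdot\rangle$ takes values in $4\Z$ on the weights of the universal covers of $H$ and $H'$.
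Let $\varpi$ be a large prime and $\zeta=e^{2\pi\mi/\varpi}$.
In the integer $2D|\lambda+\delta+\frac\beta2|^2$, taken modulo $\varpi$, we may replace $\frac\beta2$ by $\frac{\varpi+1}2\beta$.
This vector lies in $L$, so the shift does not change a mean over $L$.
By \eqref{eq:riemann},
\[
\mathcal G_1(2\pi D/\varpi)=\mathcal G_0(2\pi D/\varpi)\sum_\beta\zeta^{D|\beta|^2/2}.
\]
The first factor on the right is nonzero by Lemma~\ref{lem:rank}, so the sum is the same for $H$ and $H'$.
For large $\varpi$ all the exponents lie between $0$ and $\varpi-2$.
Since $1,\zeta,\dots,\zeta^{\varpi-2}$ are linearly independent over $\mathbb Q$, the two multisets of exponents coincide.
\end{proof}

\section{The universal cover}\label{sec:cover}

In this section we prove the following.

\begin{theorem}\label{thm:cover}
The spaces $Y'$ and $Y$ are isometric.
\end{theorem}

We apply Lemma~\ref{lem:rank} to $M$ and $X$ with a common $D$.
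Lemma~\ref{lem:dual} applies too, because the pointwise heat coefficients of $Y'$ and $Y$ are the numbers $a_j^0/\vol$ of $M$ and $X$.
Together with Proposition~\ref{prop:local}, this shows that
\begin{equation}\label{eq:invariants}
Y\text{ and }Y'\text{ have the same }n,\ r,\ N,\ w,\ m_1,\ m_2,\ m_3.
\end{equation}
Moreover, eigenfunctions of $M$ lift to $Y'$, so
\begin{equation}\label{eq:inclusion}
\Spec_0(X)\subset\Spec_0(Y'),\quad\text{with multiplicities.}
\end{equation}
By \eqref{eq:invariants}, $Y'$ is uniform if and only if $Y$ is.
The theorem thus follows from Propositions~\ref{prop:uniform}, \ref{prop:irreducible} and \ref{prop:compare} below.

\subsection{Uniform spaces}
We begin with an observation on Coxeter numbers.

\begin{lemma}\label{lem:ADE}
Let $\Phi$ be an irreducible simply laced root system.
Let $\Phi'$ be a simply laced root system of the same rank, all of whose components have the Coxeter number of $\Phi$.
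Then $\Phi'\simeq\Phi$, or $(\Phi,\Phi')$ is $(\ty A_{17},\ty D_{10}+\ty E_7)$ or $(\ty D_{16},\ty E_8+\ty E_8)$.
\end{lemma}

\begin{proof}
The systems with Coxeter number $h$ are $\ty A_{h-1}$, $\ty D_{h/2+1}$ for even $h\geq6$, and $\ty E_6$, $\ty E_7$, $\ty E_8$ for $h=12,18,30$.
For fixed $h$ their ranks are distinct.
The only ways of writing one of these ranks as a sum of smaller ones are $17=10+7$ and $16=8+8$.
\end{proof}

\begin{proposition}\label{prop:uniform}
If $Y$ is uniform, then $Y'\simeq Y$.
\end{proposition}

\begin{proof}
Every irreducible factor of $Y'$ appears in Table~\ref{table:uniform}, with the same $\mu$ as $Y$.

\smallskip\noindent\emph{Case $\mu<\frac12$.}
The only spaces in the table that share a value of $\mu$ are the pair $S^5$, $\ty{EIV}$ and the pairs $\ty{CII}(m,m)$, $\ty{AII}(2m+1)$, where $\ty{CII}(1,1)=S^4$.
Within each pair, the two vectors $(n,r)$ are linearly independent.
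So $(n,r)$ determines the number of factors of each kind, and $Y'\simeq Y$.

\smallskip\noindent\emph{Case $\mu>\frac12$.}
The factors of $Y'$ are split and simply laced, with the Coxeter number $h$ of $Y$.
It suffices to exclude the two exceptions in Lemma~\ref{lem:ADE}.
If $\alpha_0$ is the highest root, then $V_{2\alpha_0}$ descends to $X$ and has eigenvalue $2+\frac2h$.

For $\ty A_{17}$, the eigenvalue $\frac{19}9$ thus has multiplicity at least $28917$ in $X$.
The positive eigenvalues up to $\frac{19}9$ are $\frac{10}9$ and $\frac{19}9$ for $\ty{BDI}(10,10)$, and $\frac53$ and $\frac{19}9$ for $\ty{EV}$.
In both factors $\frac{19}9$ comes only from $V_{2\alpha_0}$.
Its multiplicity in $Y'$ is therefore $13090+7371<28917$.

For $\ty D_{16}$, the eigenvalue $\frac{31}{15}$ has multiplicity at least $86768$ in $X$, and only $2\cdot27000$ in $\ty{EVIII}\times\ty{EVIII}$.
Both exceptions contradict \eqref{eq:inclusion}.

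\smallskip\noindent\emph{Case $\mu=\frac12$.}
Now $Y$ is a simple Lie group and $Y'$ is a semisimple Lie group.
Since $\dim\Iso(M)=2n=\dim\Iso(Y')$, the group $\Gamma$ commutes with all left and right translations.
So $M$ is a quotient of $Y'$ by a central subgroup, and Lemma~\ref{lem:lengths} applies to $M$ and $X$.

Suppose that $Y$ is simply laced.
Then so are all the factors of $Y'$, with the same Coxeter number, and again only the exceptions in Lemma~\ref{lem:ADE} remain.
The adjoint representation gives the eigenvalue $2$ of $X$, with multiplicity at least $n^2$.
In $\ty E_8\times\ty E_8$, this eigenvalue has multiplicity $2\cdot248^2<496^2$.
The only positive eigenvalues below $2$ of $\Spin(20)$ and $\ty E_7$ are $\frac{19}{18}$ and $\frac{19}{12}$.
So the multiplicity of $2$ in their product is $190^2+133^2<323^2$.
Again \eqref{eq:inclusion} fails.

Suppose that $Y$ is not simply laced.
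Comparing the longest roots, we find a simple factor $Y_1$ of $Y'$ with the same dual Coxeter number as $Y$.
Its rank is at most $r$, and its multiset of root lengths is contained in that of $Y$.
\begin{itemize}
\item Let $Y$ be of type $\ty B_r$ with $r\geq3$, $\ty F_4$ or $\ty G_2$.
The other simple types with the same $h^\vee$ have larger rank, except for $\ty F_4$ when $Y$ is of type $\ty B_5$.
But $\ty F_4$ has $24$ short roots, and $\ty B_5$ has only $10$.
\item Let $Y$ be of type $\ty C_r$ with $r\geq2$, so that it has $2r$ long roots.
The other simple types with $h^\vee=r+1$ have more long roots, except for $\ty G_2$ when $r=3$.
But the short roots of $\ty G_2$ have a length that does not occur in $\ty C_3$.
\end{itemize}
Hence $Y_1\simeq Y$, and $Y'=Y_1$ by dimension.
\end{proof}

\subsection{Irreducibility in the non-uniform case}
Here the pair $(r,N)$ does most of the work.

\begin{lemma}\label{lem:three}
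Suppose that $Y$ is not uniform and that $Y'$ is reducible.
Then $Y$ is in Table~\ref{table:BC}, and $Y'=Y_1\times Y_2$ in one of the following ways:
\begin{enumerate}
\item $r=5$, $Y_1$ has root system $\ty F_4$, and $Y_2$ has rank one;
\item $r=8$, $Y_1$ has root system $\ty E_7$, and $Y_2$ has rank one;
\item $r=12$, $Y_1$ has root system $\ty E_8$, and $Y_2$ has root system $\ty F_4$.
\end{enumerate}
\end{lemma}

\begin{proof}
A reducible system of rank $2$ has $N=2<6$, and one of rank $4$ has $N\leq12<24$.
So the root system of $Y$ is neither $\ty G_2$ nor $\ty F_4$, and $N=r^2$.

Let $(r_i,N_i)$ be the invariants of the irreducible factors of $Y'$.
Then
\[
\sum_i(N_i-r_i^2)=\sum_ir_i(r-r_i),
\]
so some factor satisfies $N_i-r_i^2\geq r_ik$, with $k=r-r_i\geq1$.
The difference $N_i-r_i^2$ is positive only for $\ty G_2$, $\ty F_4$, $\ty E_7$, $\ty E_8$, where it equals $2$, $8$, $14$, $56$.
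Accordingly, $k$ is at most $1$, $2$, $2$, $7$.

The remaining factors have total rank $k$ and $(r_i+k)^2-N_i$ indivisible positive roots.
This number must be at least $k$.
It must also be at most $1,6,9,24,25,36,63$ for $k=1,\dots,7$ respectively.
The only solutions are $\ty F_4$ or $\ty E_7$ with $k=1$, and $\ty E_8$ with $k=4$ and $24$ remaining roots.
\end{proof}

\begin{proposition}\label{prop:irreducible}
If $Y$ is not uniform, then $Y'$ is irreducible.
\end{proposition}

\begin{proof}
We exclude the products in Lemma~\ref{lem:three} for each family in Table~\ref{table:BC}.
By Table~\ref{table:exc} and \eqref{eq:w-rank1}, $w(Y')$ is less than $36$, $49$, $114$ for $r=5,8,12$ respectively.
Also, the spaces in Table~\ref{table:exc} have $\lambda_1\geq\frac43$.
By \eqref{eq:inclusion}, an eigenvalue of $X$ in $(0,\frac43)$ therefore forces $r\neq12$, and it is an eigenvalue of $Y_2$.

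\smallskip\noindent\emph{Case $Y=\ty{CII}(r,q)$.}
Here $w$ increases with $q$.
For $q=r+1$ it already exceeds $36$, $90$, $199$ for $r=5,8,12$.

\smallskip\noindent\emph{Case $Y=\ty{DIII}(2r)$ or $\ty{DIII}(2r+1)$.}
For $r=8,12$ we have $w>75$ and $w>176$, which is too large.
For $r=5$, the pair $(n,w)$ is $(90,\frac{245}9)$ or $(110,\frac{67}2)$, and we need $w-4<w(Y_1)\leq w-1$.
The first pair admits no $Y_1$.
The second admits only $\ty{EIX}$, whose dimension exceeds $110$.

\smallskip\noindent\emph{Case $Y=\ty{CI}(r)$.}
The dimensions $30$, $72$, $156$ force $Y'$ to be $\ty{FI}\times S^2$, $\ty{EV}\times S^2$, $\ty{EVIII}\times\ty{FI}$ respectively.
The positive eigenvalues below $2$ of these products lie in $\{1,\frac{13}9,\frac53\}$.
But $V_{2(e_1+e_2)}$ descends to $X$, and its eigenvalue $\frac{2r+1}{r+1}$ is $\frac{11}6$, $\frac{17}9$ or $\frac{25}{13}$.

\smallskip\noindent\emph{Case $Y=\ty{BDI}(r,q)$.}
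The module $V_{2e_1}$ descends to $X$.
Its eigenvalue $\frac\ell{\ell-2}$ lies in $(1,\frac43)$ because $\ell\geq11$.
So $r\neq12$, and \eqref{eq:spec-rank1} gives $Y_2=S^{\ell-1}$.
Comparing dimensions, $(r-1)\ell=\dim Y_1+r^2-1$, which determines $\ell$.
In no case is $w(Y)=w(Y_1)+1$:
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccccc|cc}
Y_1&\ty{FI}&\ty{EII}&\ty F_4&\ty{EVI}&\ty{EIX}&\ty{EV}&\ty E_7\\ \hline
\ell&13&16&19&22&34&19&28\\
w(Y)&\frac{155}{11}&\frac{115}7&\frac{305}{17}&19&\frac{85}4&\frac{528}{17}&\frac{552}{13}\\
w(Y_1)+1&\frac{35}3&15&\frac{55}3&21&\frac{161}5&\frac{80}3&\frac{136}3
\end{array}
\]

\smallskip\noindent\emph{Case $Y=\ty{AIII}(r,q)$.}
If $q>r$, then $V_{2e_1}$ descends to $X$ and has eigenvalue $1$.

For $r=12$ we must therefore have $q=12$.
Then $n=288$ forces $Y'=\ty E_8\times\ty{EII}$.
But $w(Y')=\frac{290}3$, while $w(Y)=\frac{289}3$.

For $r=8$ we have $w=128-\frac{1360}\ell\geq43$, so $Y_1=\ty E_7$.
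The conditions $n>133$ and $w<49$ leave only $q=9$.
Then $Y_2=S^{11}$ and $w(Y')=\frac{136}3$, while $w(Y)=48$.

For $r=q=5$ we have $(n,w)=(50,17)$, which forces $Y_1=\ty{EII}$.
Then $Y_2$ has dimension $10$ and $w(Y_2)=3$, contrary to \eqref{eq:w-rank1}.

Finally, let $r=5<q$.
Since $1$ is an eigenvalue of $Y_2$, we get $Y_2=\C P^m$ with $m\geq1$.
Hence $1\leq w-w(Y_1)<2$, where $w=50-\frac{330}\ell$ and $\ell\geq11$.
The only solution is $\ell=19$ with $Y_1=\ty{EIX}$.
Then $m=14$ and $w(Y')=\frac{496}{15}$, while $w(Y)=\frac{620}{19}$.
\end{proof}

\subsection{Comparing irreducible spaces}
It remains to see that our invariants separate the irreducible non-uniform spaces.

\begin{proposition}\label{prop:compare}
Two irreducible non-uniform spaces with the same $n$, $r$, $N$, $w$ and $m_2$ are isometric.
\end{proposition}

\begin{proof}
There is only one such space with root system $\ty G_2$, and the four with root system $\ty F_4$ have different dimensions.
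So we may assume that both spaces are in Table~\ref{table:BC}.
Within one row, $r$ and $x=n/r$ determine the space.
We compare different rows for the same $r$ and $x$.

Let $w_\R(x)$, $w_\C(x)$, $w_\Hy(x)$ be the expressions for $w$ in the first three rows, with $q=x$, $\frac x2$, $\frac x4$ respectively.
By \eqref{eq:rho}, the difference $w_\C-w_\R$ is a positive multiple of
\[
rx^2-(r^2+4r-2)x+2r+\tfrac23(4-r)(r^2-1).
\]
This polynomial is increasing for $x\geq2r$, and equals $\frac43(r-1)^2(r-2)$ at $x=2r$.
So $w_\R<w_\C$ for $r\geq2$ and $x\geq2r$, except for $(r,x)=(2,4)$, where $\ty{BDI}(2,4)\simeq\ty{AIII}(2,2)$.
Similarly, $w_\Hy-w_\C$ is a positive multiple of
\[
2rx(x-2r-4)-\tfrac{16}3(r-1)(r^2-1)-8r,
\]
which is positive for $x\geq4r+4$.
This separates the three families of Grassmannians.

The spaces $\ty{DIII}(2r)$ and $\ty{DIII}(2r+1)$ have $x=4r-2$ and $x=4r+2$, so they need not be compared with $\ty{CII}$.
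For them, $w-w_\C$ is a positive multiple of
\[
(r-1)(4r^2-18r+5)\qquad\text{and}\qquad(r-1)(4r^2-1)
\]
respectively.
Neither vanishes at an integer $r\geq2$.
They also satisfy $w>r^2>w_\R$, except for $\ty{DIII}(4)$ and $\ty{DIII}(6)$.
We have $\ty{DIII}(4)\simeq\ty{BDI}(2,6)$, while $\ty{DIII}(6)$ has $w=\frac{43}5$ and $w_\R=\frac{79}{11}$.

For $\ty{EIII}$ we have $x=16$, and $w=\frac{23}3$ differs from $w_\R=\frac{15}4$, $w_\C=6$ and $w_\Hy=\frac{54}7$.
For $\ty{EVII}$ we have $x=18$, and $w=\frac{115}9$ differs from $w_\R<9$ and $w_\C=\frac{73}6$.

Finally, $\ty{CI}(r)$ has $x=r+1$, and the only other space with this value is $\ty{BDI}(r,r+1)$.
The values of $\mu_j$ for $\ty{CI}(r)$ are $1$ and $\frac{r+2}{2r+2}$.
The difference between the two values of $m_2$ is therefore
\[
\frac{r(r^2+3r+4)}{4(r+1)}-\frac{r(r+1)(2r^2-1)}{2(2r-1)^2}=\frac{3r(r-1)(r-2)}{4(r+1)(2r-1)^2}.
\]
It vanishes only for $r=2$, and $\ty{CI}(2)\simeq\ty{BDI}(2,3)$.
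\end{proof}

\section{Spectral uniqueness}\label{sec:unique}

We can now identify the quotient.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:cover}, we may write $M=\Gamma\backslash Y$ and $X=\Gamma_0\backslash Y$.
The Killing fields of $M$ are the $\Gamma$-invariant elements of $\fg$.
Proposition~\ref{prop:local} gives $\dim\Iso(M)=\dim\Iso(X)=\dim\fg$.
So $\Gamma$ acts trivially on $\fg$, that is, $\Gamma\subset Z$.
Since the volumes agree, $|\Gamma|=|\Gamma_0|$.
If $Z$ is cyclic, then $\Gamma=\Gamma_0$ and we are done.

Otherwise $Y$ is $\Spin(2r)$ or $\ty{BDI}(r,r)$ with $r\geq4$ even, and $Z\simeq\Z_2\times\Z_2$.
We may assume that $\Gamma$ and $\Gamma_0$ have order two.
The spherical representations are indexed by the dominant weights $\nu$ of $\ty D_r$.
They are $W_\nu^*\otimes W_\nu$ for $\Spin(2r)$, and $W_{2\nu}$ for $\ty{BDI}(r,r)$.
Each of the three quotients of order two retains the weights in the root lattice and in one other coset, namely the vector coset or one of the two half-spin cosets.

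Automorphisms of the Dynkin diagram are induced by isometries of $Y$.
So the two half-spin quotients are isometric, and for $r=4$ all three quotients are isometric.

Let $r\geq6$.
The smallest nonzero dominant weights in the vector coset, the root lattice and a half-spin coset are the fundamental weights $\omega_1$, $\omega_2$ and a half-spin weight.
Their eigenvalues are proportional to
\[
2r-1,\quad4r-4,\quad\tfrac14r(2r-1)
\]
for $\Spin(2r)$, and to
\[
r,\quad2r-1,\quad\tfrac14r^2
\]
for $\ty{BDI}(r,r)$.
In both cases the first number is strictly the smallest.
Hence the first positive eigenvalue of $\Delta_0$ distinguishes the vector quotient from the half-spin quotients.
We conclude that $M$ is isometric to $X$.
\end{proof}

\end{document}
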